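# Expansion of a gas into vacuum: well-posedness, global existence and scattering without the physical vacuum condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free boundary isentropic Euler equations in every dimension and for every $\gamma>1$. We prove local well-posedness with no nondegeneracy assumption at the vacuum: the initial enthalpy may be the positive part of any smooth compactly supported function. We then give a pointwise criterion for global existence. It yields the Grassin–Serre theorem for the free boundary problem, with arbitrary domains and velocities far from affine, and eternal three-dimensional solutions of every genus. Finally, we classify the solutions that expand linearly in all directions by their scattering data, and show that all of them are nonlinearly stable.

## 1. Introduction

Let $d\ge1$, $\gamma>1$, and put $\kappa=\gamma-1$, $\alpha=1/\kappa$, $\beta=d\kappa$. A gas with pressure $\rho^\gamma$, velocity $u$ and enthalpy $h=\gamma\rho^\kappa/\kappa$ satisfies
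$$(\partial_t+u\cdot\nabla)h+\kappa h\operatorname{div}u=0,\qquad(\partial_t+u\cdot\nabla)u+\nabla h=0\quad\text{in }\Omega(t).\tag{1}$$
The boundary $\partial\Omega(t)$ moves with the gas, and $h=0$ there. The sound speed is $\sqrt{\kappa h}$.

### 1.1 Known results

Local existence is known in two separate regimes. If $\sqrt h$ is smooth, the system is symmetric hyperbolic and the boundary does not accelerate (Makino–Ukai–Kawashima [11], Chemin [1]). If $\nabla h\neq0$ on the whole boundary, the *physical vacuum* condition, well-posedness is due to Coutand–Shkoller [2], Jang–Masmoudi [9] and, at low regularity, Ifrim–Tataru [6]. Other decay rates, and the breakdown of the first regime in one dimension, are studied in [7, 8]. I know of no existence theory that covers both regimes and their mixtures.

In the first regime, Serre [14] and Grassin [4] proved global existence for small densities. Grassin allows initial velocities whose gradient has spectrum bounded away from $(-\infty,0]$.

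With a physical vacuum, Sideris [17] constructed global affine solutions. The stability of those expanding in all directions was proved by Hadžić–Jang [5] for $\gamma\le5/3$ and by Shkoller–Sideris [16] for all $\gamma$; see [13] for variable entropy. Parmeshwar–Hadžić–Jang [12] allowed general small densities on a ball, with velocity close to $x$. These results all require a nearly affine velocity and a nearly ellipsoidal domain. To my knowledge, solutions with prescribed asymptotics were known only within the affine class [17].

### 1.2 Setting

Let $\Omega\subset\mathbb R^d$ be open and let $w\in C^\infty(\Omega)$ be positive. Set
$$\ell=(w+|\nabla w|^2)^{1/2},\qquad[f]_j=\sup_\Omega w^{j/2}|\nabla^jf|.$$
Let $\mathcal B$ be the Fréchet space of smooth tensor fields with $[f]_j<\infty$ for all $j\geq0$. Let $\mathcal X$ be the Fréchet space of vector fields $X$ with $X/\ell$ bounded and $\nabla X\in\mathcal B$.

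We call $w$ a **profile** if $\{w\ge c\}$ is compact for every $c>0$ and $\nabla^2w\in\mathcal B$. A profile is **extendable** if it is the restriction of a function on $\mathbb R^d$ with Lipschitz gradient.

For example, let $f\in C^\infty(\mathbb R^d)$ be arbitrary and let $\Omega$ be a bounded union of components of $\{f>0\}$. Then $f|_\Omega$ is an extendable profile. Every bounded open set arises in this way. The boundary may have corners and cusps, and it may accelerate in some places and not in others.

For a map $\eta:\Omega\to\mathbb R^d$ write $F=\nabla\eta$. We call $\eta$ **admissible** if $F\in\mathcal B$ and $\inf\det F>0$. The Lagrangian form of (1) is
$$\eta_{tt}=\mathcal N(\eta):=-\partial h,\qquad h=w(\det F)^{-\kappa},\qquad\partial=F^{-T}\nabla.\tag{2}$$
Thus $\partial$ is the Eulerian gradient. We write $u=\eta_t$, $G=\partial u=F_tF^{-1}$ and $H=\partial^2h$.

A **regular solution** is a smooth solution, admissible at each time, for which $F,F^{-1},F_t$ are bounded in $\mathcal B$ on compact time intervals. As long as $\eta(t)$ is bi-Lipschitz, it solves (1) on $\Omega(t)=\eta(t,\Omega)$. Equation (2) does not detect collisions between distant parts of the gas, so we prove injectivity separately.

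A regular solution on $[T,\infty)$ is **freely expanding** if $F/t$ and $tF^{-1}$ are bounded in $\mathcal B$ for large $t$.

### 1.3 Results

**Theorem A (well-posedness).** *Let $w$ be a profile, $\eta_0$ admissible and $\nabla u_0\in\mathcal B$.*

1. *There is a unique maximal regular solution on an interval $[0,T^*)$, $T^*>0$, with data $(\eta_0,u_0)$. If $T^*<\infty$, then $|G|+|H|$ is unbounded on $[0,T^*)\times\Omega$.*
2. *Let $\eta_0=\mathrm{id}$. If $w$ is extendable and $u_0$ is Lipschitz, then $\eta(t)$ is bi-Lipschitz for small $t$.*
3. *Let $\eta_0=\mathrm{id}$. If all derivatives of $\nabla^2w$ and $\nabla u_0$ are bounded on $\Omega$, then so are all derivatives of $F$, locally uniformly in $t\in[0,T^*)$.*

The theorem is sharp on the scale of power laws.

**Corollary 1.** *Let $\Omega$ be smooth and bounded and $u_0\in C^\infty(\overline\Omega)$. Let $w$ be smooth and positive, with $w=\operatorname{dist}(\cdot,\partial\Omega)^\lambda$ near $\partial\Omega$, $\lambda>0$. Then (2) has a smooth local solution with data $(\mathrm{id},u_0)$ and bounded $\nabla\eta_t$ if and only if $\lambda=1$ or $\lambda\ge2$.*

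For a matrix $G_0$ and a symmetric matrix $H_0$, consider the equation of affine motions
$$A_{tt}=-(\det A)^{-\kappa}A^{-T}H_0,\qquad A(0)=\mathrm{Id},\quad A_t(0)=G_0.\tag{3}$$
Let $\mathcal U$ be the set of pairs $(G_0,H_0)$ for which $A$ exists for all $t\geq0$ and $A(t)/t$ has an invertible limit. This set is open (Lemma 8). It contains $(G_0,0)$ exactly when $G_0$ has no eigenvalue in $(-\infty,0]$.

**Theorem B (global existence).** *Let $N=d+\lfloor\alpha\rfloor+8$. For every compact $\mathcal K\subset\mathcal U$ there are $\varepsilon_0,C>0$, depending only on $\mathcal K,d,\gamma$, with the following property. Suppose $w$ is a profile, $\nabla u_0\in\mathcal B$, and*
$$(\nabla u_0(x),\nabla^2w(x))\in\mathcal K\ \text{ for all }x\in\Omega,\qquad\varepsilon:=\sum_{j=1}^N\big([\nabla u_0]_j+[\nabla^2w]_j\big)\le\varepsilon_0.$$
*Then the solution with data $(\mathrm{id},u_0)$ is global and freely expanding. If $A_x$ solves (3) for the pair $(\nabla u_0(x),\nabla^2w(x))$, then*
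$$|\nabla\eta(t,x)-A_x(t)|\le C\varepsilon(1+t),\qquad|\eta_{tt}|\le C\ell\,(1+t)^{-1-\beta}.\tag{4}$$

Neither $\nabla^2w$ nor the oscillation of $\nabla u_0$ has to be small. They only have to vary slowly over the distance that sound travels in unit time. For smooth data, the global existence theorems of [5, 12, 16] correspond to taking $\mathcal K$ to be a small neighbourhood of one point.

**Corollary 2 (Grassin–Serre theorem with a free boundary).** *Let $w$ be an extendable profile and $\nabla u_0\in\mathcal B$. Suppose that for some $c>0$,*
$$|x-x'+t(u_0(x)-u_0(x'))|\ge c(1+t)|x-x'|\qquad(x,x'\in\Omega,\ t\ge0).$$
*For all small $\delta>0$, the solution of (1) with data $(\delta w,u_0)$ is global and freely expanding, and $|\eta(t,x)-\eta(t,x')|\ge\frac c2(1+t)|x-x'|$.*

By Hadamard's inverse function theorem, the displayed condition holds if $u_0$ is defined on $\mathbb R^d$, has bounded gradient, and satisfies Grassin's spectral condition.

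Serre [15] showed that for odd $d$ and $\gamma\le1+\frac1{d-1}$, no nontrivial solution with $C^1$ sound speed and smoothly bounded compact support exists for all $t\in\mathbb R$. With an accelerating boundary, the ellipsoids of [17] do exist for all times. There are many other examples.

**Corollary 3 (eternal solutions of every genus).** *Let $D\subset\mathbb R^2$ be a smooth bounded connected domain, with a nondegenerate defining function $f$ that is positive in $D$. For small $\delta>0$, take*
$$w=\delta f(x_1,x_2)-\tfrac12x_3^2,\qquad u_0=(-x_2,x_1,0)$$
*on $\{(x_1,x_2)\in D,\ w>0\}$. These data generate a smooth physical vacuum solution of (1), without self-intersection, for all $t\in\mathbb R$.*

The last theorem concerns solutions of any size.

**Theorem C (scattering and stability).** *Let $w$ be any profile.*

1. *Every freely expanding solution has an admissible asymptotic velocity $v$, and $\eta_t=v+O(t^{-\beta})$ in $\mathcal X$.*
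2. *Every admissible $v$ is the asymptotic velocity of a freely expanding solution $\eta_*$ with the following properties. Identify solutions that agree for large $t$. Then*
$$\eta\longmapsto\xi=\lim_{t\to\infty}(\eta-\eta_*)$$
*is a bijection from the freely expanding solutions with asymptotic velocity $v$ onto $\{\xi:\nabla\xi\in\mathcal B\}$. If $\beta>1$, then $\eta=tv+\xi+o(1)$. If $w$ is extendable, $v$ is bi-Lipschitz and $\xi$ is Lipschitz, then $\eta(t)$ is bi-Lipschitz for large $t$.*
3. *Let $\eta$ be freely expanding on $[0,\infty)$. Replace $w$ by $e^\phi w$ and add $(X_0,X_1)$ to the initial data. If $\phi,\nabla X_0,\nabla X_1$ lie in a sufficiently small neighbourhood of $0$ in $\mathcal B$, and $X_1$ has sufficiently small Lipschitz constant, then the new solution is global and freely expanding.*

Taking $v=\mathrm{id}$ gives $t^\beta h\to w$. So every profile is the final shape of an expanding gas cloud.

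We treat only smooth data. Shocks, and solutions that expand more slowly in some direction, are not covered.

### 1.4 Method

The main tool is the energy (13). It uses only ordinary Eulerian derivatives. It needs no tangential vector fields, curl estimates or elliptic estimates, so its constants do not depend on the boundary.

The weights are those of [6, 9], localized in the manner of Kato's uniformly local spaces [10]. The similarity variables come from [5, 12, 16]. Differences are estimated by relative energy [3] together with Cauchy's invariants.

We use one external existence result. Call a profile *nondegenerate* if $\Omega$ is smooth and bounded, $w\in C^\infty(\overline\Omega)$, and $\nabla w\ne0$ on $\partial\Omega$.

**Fact** (Ifrim–Tataru [6]). *For a nondegenerate profile and $u_0\in C^\infty(\overline\Omega)$, equation (2) has a solution $\eta\in C^\infty([0,T]\times\overline\Omega)$ with data $(\mathrm{id},u_0)$, for some $T>0$.*

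In the arXiv numbering, Theorem 2 of [6] gives existence in weighted Sobolev spaces of every high order. The continuation criterion, Theorem 4, makes $T$ independent of the order.

## 2. Analysis on an arbitrary profile

In this section $\eta$ is admissible and, for some $K\ge1$,
$$|\nabla^2w|,\ |F|,\ |F^{-1}|,\ |H|\le K.\tag{5}$$
Implicit constants depend on $d,\gamma,K$ and the orders and exponents involved, but never on $\Omega$. We use $y=\eta(x)$ as local coordinates on $\Omega$, with $dy=\det F\,dx$. Note that $h\approx w$, that the sets $\{h\ge c\}$ are compact, and that $|\nabla\ell|\le2K$.

**Lemma 1.** *Let $x_0\in\Omega$ and $r=\ell(x_0)$. Then $h+|\partial h|^2\approx r^2$ at $x_0$. Moreover, in the coordinates $z=y-\eta(x_0)$, the set $\Omega$ contains a cone*
$$\Gamma=\{z\cdot\mathbf n\ge|z|/2,\ |z|\le cr\},\qquad|\mathbf n|=1,\quad c\approx1,$$
*on which $h\gtrsim r|z|$, $\ell\approx r$ and $|x-x_0|\lesssim r$.*

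*Proof.* At $x_0$ put $r'=(h+|\partial h|^2)^{1/2}$ and write $\partial h=|\partial h|\mathbf n$. Then $h/r'+|\partial h|\ge r'$ at $x_0$. Along a ray with $z\cdot\mathbf n\ge|z|/2$ and $|z|\le r'/(2K)$, Taylor's formula therefore gives
$$h\ge\tfrac12h(x_0)+\tfrac14r'|z|.$$
The ray stays in a compact subset of $\Omega$, so it can be continued to this length.

At $z=\epsilon r'\mathbf n$ we get $\epsilon r'^2\lesssim w\le\ell^2\lesssim r^2+\epsilon^2r'^2$. A small fixed $\epsilon$ gives $r'\lesssim r$. Exchanging the roles of $(h,y)$ and $(w,x)$ gives $r\lesssim r'$. The remaining claims follow from $|F^{-1}|\le K$ and $|\nabla\ell|\le2K$ if $c$ is small. ∎

Fix $x_0$ and a large exponent $P$, and define
$$\varrho=(r^2+|x-x_0|^2+\ell^2)^{1/2},\qquad\mu=r^{-d-2\alpha-2}(r/\varrho)^P,\qquad d\nu=\mu h^{\alpha+1}dy.$$
Then $\mu\approx r^{-d-2\alpha-2}$ on $\Gamma$. For $0\le2n<P-d-2\alpha-2$ we have
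$$\sqrt h\,|\partial\mu|\lesssim\mu,\qquad\int h^nd\nu\lesssim\int\mu\varrho^{2\alpha+2+2n}dy\lesssim r^{2n}.\tag{6}$$

Integration by parts produces no boundary terms, in the following sense. For a $C^1$ vector field $V$,
$$|V|\le C\mu h^{\alpha+1}\varrho\ \text{ and }\ \partial\cdot V\in L^1\quad\Longrightarrow\quad\int\partial\cdot V\,dy=0.\tag{7}$$
To see this, insert a compactly supported cutoff $\chi(h/c)$. The error is $O\big(\int_{h\le2c}\mu\varrho^{2\alpha+2}\big)$, which tends to $0$ with $c$.

We write
$$|f|_j=h^{j/2}|\partial^jf|,\qquad\|f\|_j=\big\||f|_j\big\|_{L^2(\nu)},\qquad\theta=|\partial h|/\sqrt h.$$

**Lemma 2.** *If $f$ is smooth and $m>2n+d+\alpha+1$, then $r^n|\partial^nf(x_0)|\lesssim\sum_{j=n}^m\|f\|_j$.*

*Proof.* Rescale $z$ by $r$ and $h$ by $r^2$, so that $r=1$. Put $g=\partial^nf$ and $l=m-n$. Cut $g$ off radially in $c/2\le|z|\le c$, apply Taylor's formula along rays, and average over directions. This gives
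$$|g(0)|\lesssim\int_\Gamma|z|^{l-d}|\partial^lg|+\sum_{i<l}\int_{\Gamma\cap\{|z|\ge c/2\}}|\partial^ig|.$$
Now use $h\gtrsim|z|$ and Cauchy–Schwarz. The function $|z|^{2(l-d)-(\alpha+1+m)}$ is integrable by the assumption on $m$. ∎

Apply Lemma 2 with $\eta=\mathrm{id}$. Since $\nu(\Omega)\lesssim1$, the seminorms
$$\|f\|_{(n)}=\sum_{j\le n}\sup_\Omega\ell^j|\nabla^jf|$$
define the same topology on $\mathcal B$ as the $[f]_j$. The constants depend on $w$ only through $\sup|\nabla^2w|$. In particular $\nabla^jw=O(\ell^{2-j})$ for every $j\ge0$.

Put $\|X\|_{\mathcal X,n}=\sup|X|/\ell+\|\nabla X\|_{(n)}$. We have $\mathcal N=\Psi_0(F)\nabla w+w\Psi_1(F)\nabla F$ with smooth $\Psi_i$. So for any admissible $\eta,\tilde\eta$ the chain rule gives
$$\|\mathcal N(\eta)\|_{\mathcal X,n}\le C,\qquad\|\mathcal N(\tilde\eta)-\mathcal N(\eta)\|_{\mathcal X,n}\le C\|\tilde F-F\|_{(n+2)}.\tag{8}$$
Given uniform bounds on $F^{\pm1}$ and $\tilde F^{\pm1}$, the constant is polynomial in $\|\nabla^2w\|_{(n)}$, $\|F\|_{(n+2)}$ and $\|\tilde F\|_{(n+2)}$.

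Consequently $H=-(\nabla\mathcal N)F^{-1}$ belongs to $\mathcal B$ for every admissible $\eta$. The chain rule also shows that for $f\in\mathcal B$ and $j\geq1$, the functions $\ell^j|\partial^jf|$, $|f|_j$ and $\theta|f|_j$ are bounded. This justifies the uses of (7) below.

**Lemma 3.** *Let $f,g\in\mathcal B$, $j\ge1$, $0\le i\le j$ and $2\le q<\infty$. With Lebesgue norms taken with respect to $\nu$,*
$$\big\|\theta|f|_j\big\|_{L^q}\lesssim\big\||f|_{j+1}\big\|_{L^q}+\big\||f|_j\big\|_{L^q},\tag{9}$$
$$\big\||f|_i|g|_{j-i}\big\|_{L^2}\lesssim\sum_{l=1}^j\big(\|f\|_{L^\infty}\|g\|_l+\|g\|_{L^\infty}\|f\|_l\big).\tag{10}$$

*Proof.* Apply (7) to $V=\mu h^{\alpha+2+(j-1)q/2}|\partial^jf|^q|\partial h|^{q-2}\partial h$. The derivative of the power of $h$ gives a positive multiple of $(\theta|f|_j)^q\,d\nu$. By (5) and (6), the other terms give
$$\int(\theta|f|_j)^qd\nu\lesssim\int\Big((\theta|f|_j)^{q-2}|f|_j^2+(\theta|f|_j)^{q-1}\big(|f|_j+|f|_{j+1}\big)\Big)d\nu.$$
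Young's inequality yields (9).

For (10), put $q_i=2j/i$, $M_0=\|f\|_{L^\infty}$ and $M_i=\sum_{l=1}^i\||f|_l\|_{L^{q_i}}$. We claim that $M_i^2\lesssim M_{i-1}M_{i+1}$ for $1\le i<j$. For the terms with $l<i$ this is Hölder's inequality. For $l=i$, one integration by parts gives
$$\int|f|_i^{q_i}d\nu\lesssim\int|f|_{i-1}|f|_i^{q_i-2}\big(|f|_{i+1}+(1+\theta)|f|_i\big)d\nu,$$
and Hölder's inequality and (9) prove the claim. It follows that $M_i\lesssim M_0^{1-i/j}M_j^{i/j}$. Apply this to $f$ and $g$, and use Hölder's and Young's inequalities. ∎

The next lemma will rule out collisions.

**Lemma 4.** *If $w$ is extendable, then $|X(x)-X(x')|\le C_w\|X\|_{\mathcal X,0}|x-x'|$ for all $x,x'\in\Omega$.*

*Proof.* Put $L=|x-x'|$ and $r=\ell(x)$, and let $c>0$ be small. Taylor's formula for the extension gives $\ell(x')\le C_w(r+L)$. This settles the case $L\ge cr$.

If $L<cr$, it suffices to join $x$ to $x'$ by a path of length $O(L)$ on which $w>0$. Such a path stays in $\Omega$, since $w=0$ on $\partial\Omega$. If $|\nabla w(x)|\le r/2$, then $w(x)\ge3r^2/4$ and the segment will do.

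Otherwise let $\mathbf n$ be the direction of $\nabla w(x)$. On the ball of radius $10L$ about $x$ we have $\mathbf n\cdot\nabla w\ge r/4$ and $|\nabla w|\le2r$. So $w>0$ on the polygonal path through $x$, $x+8L\mathbf n$, $x'+8L\mathbf n$, $x'$. ∎

## 3. The energy estimate

We consider the more general equation
$$\ddot\zeta+a(s)\dot\zeta=b(s)\mathcal N(\zeta),\qquad0<b\le1,\quad a\ge-K,\quad\dot b\le Kb,\tag{11}$$
with smooth $a,b$. A dot denotes $\partial/\partial s$ at fixed $x$. Equation (2) is the case $a=0$, $b=1$.

Now $u=\dot\zeta$, and $F,h,\partial,G,H$ are formed from $\zeta$. A regular solution is **$K$-bounded** if (5) holds and $|G|\le K$. Put
$$E_m=\sum_{j=1}^m\sup_\Omega(|G|_j+|H|_j),\qquad N_n=2n+d+\lfloor\alpha\rfloor+4.$$
Thus $N_2=N$.

**Proposition 5.** *A $K$-bounded regular solution of (11) on $[s_0,s]$ satisfies, for each $n\ge1$:*

1. *$\ell^n(|\partial^nG|+|\partial^nH|)(s)\le Ce^{C(s-s_0)}E_{N_n}(s_0)$, where $C=C(n,K,d,\gamma)$.*
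2. *$\|F(s)\|_{(n)}+\|\dot F(s)\|_{(n)}\le C'e^{C'(s-s_0)}$, where $C'$ depends in addition on bounds for finitely many seminorms of $\nabla^2w$, $F(s_0)$ and $\dot F(s_0)$.*

*Proof.* We have
$$\dot h=-\kappa h\,\partial\cdot u,\qquad\dot u=-au-b\,\partial h,\qquad(\partial_if)^{\cdot}=\partial_i\dot f-\partial_iu\cdot\partial f.$$
Let $k=m+2$. For ordered strings of indices $J$ of length $k$ and $I$ of length $k-1$, put
$$S_J=\partial_Jh,\qquad W_J=\partial_Ju,\qquad Q_I=\partial_I(\partial\cdot u).$$
Repeated indices and strings are summed. By Leibniz' rule,
$$\begin{aligned}\dot S_J&=-W_J\cdot\partial h-\kappa h\,\partial\cdot W_J-\kappa\sum_{i=1}^k\partial_{J_i}h\;Q_{J\setminus J_i}+\mathsf R_J,\\\dot W_J&=-aW_J-b\,\partial S_J+\mathsf R'_J,\\\dot Q_I&=-aQ_I-b\,\partial_jS_{jI}+\mathsf R''_I,\end{aligned}\tag{12}$$
where
$$|\mathsf R|\lesssim\sum_{i=0}^m|\partial^iH||\partial^{m-i}G|,\qquad|\mathsf R'|+|\mathsf R''|\lesssim\sum_{i=0}^{m+1}|\partial^iG||\partial^{m+1-i}G|.$$

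*Top order.* Set $p=\alpha+k$ and
$$\mathsf e=p\,b\,h^{p-1}|S|^2+h^p\big(|W|^2+\kappa k|Q|^2\big).\tag{13}$$
Set aside the remainders and the terms containing $a$. Since $S$ is symmetric, the other terms of (12) contribute to $\frac12\dot{\mathsf e}$ the quantity $-b$ times
$$S_JW_J\cdot\partial(h^p)+\kappa k\,S_{jI}Q_I\partial_j(h^p)+h^p\big(p\kappa\,S_J\,\partial\cdot W_J+W_J\cdot\partial S_J+\kappa k\,Q_I\partial_jS_{jI}\big).$$
Now $p\kappa=1+\kappa k$ and $\partial\cdot W_{jI}=\partial_jQ_I$. Hence this expression is exactly
$$\partial_j\Big[h^p\big(S_JW_J^j+\kappa k\,S_{jI}Q_I\big)\Big].$$
The bracket, multiplied by $b$, is $O(\sqrt h\,\mathsf e)$. By (6) and (7), this term contributes $O(\int\mu\mathsf e\,dy)$ to $\frac d{ds}\int\mu\mathsf e\,dy$. The terms containing $a$, $\dot b$, or the time derivatives of $h$ and $dy$ are bounded above in the same way. The weight $\mu$ is independent of time.

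*Lower orders.* The equations (12) at lower orders give
$$h^{j/2}|(\partial^jH)^{\cdot}|\lesssim|G|_{j+2}+\theta|G|_{j+1}+\sum_i|H|_i|G|_{j-i},$$
$$h^{j/2}|(\partial^jG)^{\cdot}+a\,\partial^jG|\lesssim b|H|_j+\sum_i|G|_i|G|_{j-i}.$$
For $1\le n<m$ define
$$\mathcal E_{n,m}=\int\mu\mathsf e\,dy+\sum_{j=n}^{m-1}\|H\|_j^2+\sum_{j=n}^m\|G\|_j^2.$$
The first term is comparable to $b\|H\|_m^2+\|G\|_{m+1}^2$. Using (9) for the term containing $\theta$, we obtain
$$\dot{\mathcal E}_{n,m}\le C(\mathcal E_{n,m}+\Pi_{n,m}).\tag{14}$$
Here $\Pi_{n,m}$ is the sum of the squared $L^2(\nu)$ norms of the products
$$|G|_i|G|_{j-i}\ \ (n\le j\le m+1),\qquad|H|_i|G|_{j-i}\ \ (n\le j<m),\qquad\sqrt b\,|H|_i|G|_{m-i}.$$

By (10), $\Pi_{1,m}\lesssim\mathcal E_{1,m}$. Also $\mathcal E_{1,m}(s_0)\lesssim E_{m+1}(s_0)^2$, uniformly in $x_0$. Take $m=N_n-1$. Gronwall's inequality and Lemma 2, applied with $m-1$ in place of $m$, prove part 1.

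For part 2, differentiate $\dot F=GF$. Then $\ell^n(\nabla^n\dot F-G\nabla^nF)$ is a polynomial in the quantities $\ell^j\partial^jG$ with $j\le n$ and $\ell^j\nabla^jF$ with $j<n$. Induction on $n$ and Gronwall's inequality finish the proof. ∎

At the lowest order the equations read
$$\begin{gathered}\dot F=GF,\qquad\dot G+aG+G^2+bH=0,\\\dot H+G^TH+HG+\kappa(\operatorname{tr}G)H=O\big(\ell|\partial G|+\ell^2|\partial^2G|\big).\end{gathered}\tag{15}$$

**Lemma 6.** *There is $s_K>0$, depending only on $K,d,\gamma$, with the following property. Suppose that at time $s_0$ a regular solution of (11) satisfies $|\nabla^2w|,|F^{\pm1}|,|G|,|H|\le K/2$ and $E_N\le K$. Then it is $K$-bounded on the part of $[s_0,s_0+s_K]$ where it exists.*

*Proof.* While the solution is $K$-bounded and $s\le s_0+1$, Proposition 5 bounds the error in (15). So $|F^{\pm1}|$, $|G|$ and $|H|$ grow at a rate at most $C(K)$. A continuity argument concludes. ∎

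## 4. Comparison of two solutions

Let $\tilde\zeta$ solve (11), and let $\zeta$ solve (11) with a force $R$ added to the right side. We allow $R$ to be piecewise smooth in time. Assume that both are regular and $K$-bounded. Put $X=\tilde\zeta-\zeta$ and $Y=\nabla X$.

**Lemma 7.** *There is $c_0(K)>0$ with the following property. Suppose $|Y|\le c_0$ and $\|R\|_{\mathcal X,0}\le\delta$ on $[s_0,s]$. Suppose that at time $s_0$ we have $|Y|+|\dot Y|\le\delta$, and that either $|\dot X|\le\delta\ell$ or $\dot X$ is $\delta$-Lipschitz. Then for $n\ge0$ and $0<\lambda\le1$,*
$$\|Y(s)\|_{(n)}\le C\lambda^{-C}b(s)^{-1/2}e^{C(s-s_0)}\delta+C\lambda\|Y(s)\|_{(n+1)},\qquad C=C(n,K,d,\gamma).$$

*Proof.* Let $\Phi(F)=\gamma^{-1}(\det F)^{-\kappa}$. By Piola's identity,
$$w^\alpha\mathcal N(\zeta)=\nabla\cdot\big(w^{\alpha+1}\Phi'(F)\big).\tag{16}$$
With $Z=YF^{-1}$, the relative energy is
$$\Phi_{\rm rel}:=\Phi(\tilde F)-\Phi(F)-\Phi'(F):Y=\tfrac\kappa2\Phi(F)\big(\operatorname{tr}Z^2+\kappa(\operatorname{tr}Z)^2\big)+O(|Y|^3).$$
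Put $B=F^TY-Y^TF=F^T(Z-Z^T)F$. Since $\operatorname{tr}Z^2=|Z|^2-\frac12|Z-Z^T|^2$, we have $\Phi_{\rm rel}+C_1|B|^2\approx|Y|^2$ for large $C_1$ and small $c_0$. Also
$$\dot\Phi_{\rm rel}=(\Phi'(\tilde F)-\Phi'(F)):\dot Y+O(|Y|^2).$$

The matrix $F^T\nabla\mathcal N=-F^THF$ is symmetric. So the Cauchy invariant $\omega=F^T\dot F-\dot F^TF$ satisfies $\dot\omega+a\omega=O(|\nabla R|)$. For $\Sigma=\tilde\omega-\omega$ we get
$$\dot\Sigma+a\Sigma=O(|\nabla R|),\qquad\dot B=\Sigma+O(|Y|).$$
Define
$$\mathsf d=\tfrac12w^\alpha|\dot X|^2+bw^{\alpha+1}\big(\Phi_{\rm rel}+C_1|B|^2+|\Sigma|^2\big),\qquad V=bw^{\alpha+1}(\Phi'(\tilde F)-\Phi'(F))^T\dot X.$$
The preceding identities give the pointwise inequalities
$$\dot{\mathsf d}\le\nabla\cdot V+C\mathsf d+Cw^\alpha(|R|^2+w|\nabla R|^2),\qquad|V|\lesssim\sqrt w\,\mathsf d.\tag{17}$$

Fix $x_0$. In the Lipschitz case, subtract $g(s)\dot X(s_0,x_0)$ from $\tilde\zeta$, where $\ddot g+a\dot g=0$ and $\dot g(s_0)=1$. This changes neither the equation nor $Y$. In both cases we then have $|\dot X(s_0)|\le\delta\varrho$, and by (8) the ratio $\dot X/\varrho$ stays bounded.

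Integrate (17) against $\mu\,dx$, using (6) and (7) for the identity map. This yields
$$b(s)\int\mu w^{\alpha+1}|Y(s)|^2dx\le Ce^{C(s-s_0)}\delta^2.$$
Finally, let $\Gamma$ be the cone of Lemma 1 for the identity map. On $\lambda\Gamma$, compare $Y$ with its Taylor polynomial of degree $n$ at $x_0$. All norms on polynomials of degree at most $n$ are equivalent, so
$$\sum_{j\le n}(\lambda r)^j|\nabla^jY(x_0)|\lesssim\lambda^{-\frac{d+\alpha+1}2}\Big(\int\mu w^{\alpha+1}|Y|^2dx\Big)^{1/2}+\lambda^{n+1}\|Y\|_{(n+1)}.$$
Divide by $\lambda^n$ and take the supremum over $x_0$. ∎

## 5. Proofs of Theorem A and Corollary 1

**Uniqueness.** Two regular solutions with the same data satisfy $|Y|\le c_0$ for a short time. Lemma 7 with $\delta=0$ and $\lambda\to0$ gives $Y=0$. The equation then gives $X=0$. The usual continuation argument extends this to the common interval of existence.

**Existence for nondegenerate profiles.** Here $\ell\approx1$ and $\mathcal B=C^\infty(\overline\Omega)$. If $\eta_0$ is an embedding of $\overline\Omega$, the Fact applies after relabelling.

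In general, choose finitely many balls $U_i$ such that $\eta_0$ embeds $\overline\Omega\cap\overline U_i$ and the concentric balls $\frac14U_i$ cover $\overline\Omega$. Let $\phi_i\ge0$ be smooth and vanish exactly on $\frac12\overline U_i$. Let $L_i$ be a large regular value of $w/\phi_i$. Then $w-L_i\phi_i$, on the set where it is positive, is a nondegenerate profile inside $U_i$. So the Fact gives a solution of (2) on each $\overline\Omega\cap\frac12U_i$.

Integrate (17) over shrinking balls, noting that $V=0$ on $\partial\Omega$. This shows that the local solutions agree on the overlaps of the $\frac14U_i$ for a short time. They patch together to a solution on $\overline\Omega$.

By Proposition 5(2), a solution that is $K$-bounded on a finite interval $[0,T)$ extends smoothly to $T$, and can be restarted. Hence it exists at least for the time $s_K$ of Lemma 6.

**Existence for general profiles.** By Sard's theorem there are regular values $c\downarrow0$ of $w$. Each $w-c$ is a nondegenerate profile on $\{w>c\}$. Passing to this profile does not increase the seminorms $[\cdot]_j$ of $\nabla^2w$, $\nabla\eta_0$ and $\nabla u_0$.

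By (8), Lemma 6 therefore applies with $K$ independent of $c$. The approximate solutions exist on a common interval, with the uniform bounds of Proposition 5. Time derivatives are controlled through the equation. By the Arzelà–Ascoli theorem, a subsequence converges smoothly on compact subsets to a regular solution.

**Continuation.** Suppose $T^*<\infty$ and $G,H$ are bounded. Then $F^{\pm1}$ is bounded by (15), and $E_N$ by Proposition 5. The solution can be restarted from any $t<T^*$ for a uniform time, which is a contradiction.

**Part 2.** By (8), $\eta-x-tu_0=O(t^2)$ in $\mathcal X$. Apply Lemma 4.

**Part 3.** Work on a compact time interval. Assume inductively that $\partial^jG$ and $\partial^jH$ are bounded for $j<n$, and take $P>d+2\alpha+2+2n$.

Consider a product in $\Pi_{n,m}$. If one factor has order at least $n$, that factor is controlled by $\mathcal E_{n,m}$, and the other is bounded because $G,H\in\mathcal B$. Otherwise the product is $O(h^{n/2})$, by the induction hypothesis and the boundedness of $h$. Thus (6) and (14) give
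$$\dot{\mathcal E}_{n,m}\le C\mathcal E_{n,m}+Cr^{2n},\qquad\mathcal E_{n,m}(0)\le Cr^{2n},$$
uniformly in $x_0$. By Lemma 2, $\partial^nG$ and $\partial^nH$ are bounded. The bounds on $F$ follow from $\dot F=GF$. ∎

**Proof of Corollary 1.** If $\lambda=1$, then $w$ is smooth up to the boundary. If $\lambda\ge2$, then
$$w^{j/2}|\nabla^{j+2}w|\le C_j\operatorname{dist}(\cdot,\partial\Omega)^{(\lambda-2)(1+j/2)}.$$
In both cases $w$ is a profile and Theorem A applies.

Suppose $\lambda<2$ and there is a solution with bounded $F_t$. Place the origin on $\partial\Omega$, with inner normal along the $x_d$ axis. Set
$$F_\epsilon(t,x)=F(\epsilon^{1-\lambda/2}t,\epsilon x),\qquad w_\epsilon(x)=\epsilon^{-\lambda}w(\epsilon x).$$
By (16),
$$\partial_t^2F_\epsilon=\nabla\Big(w_\epsilon^{-\alpha}\nabla\cdot\big(w_\epsilon^{\alpha+1}\Phi'(F_\epsilon)\big)\Big).$$
On compact subsets of $\{t\geq0,\ x_d>0\}$, we have $F_\epsilon\to\mathrm{Id}$ uniformly and $w_\epsilon\to x_d^\lambda$ smoothly. Passing to the limit in distributions gives $\nabla^2x_d^\lambda=0$. Hence $\lambda=1$. ∎

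## 6. Global existence

**Lemma 8.** *The set $\mathcal U$ is open. The map $(G_0,H_0)\mapsto A(t)/(1+t)$ is continuous from $\mathcal U$ to $C([0,\infty];GL^+(d))$.*

*Proof.* While $A/(1+t)$ stays in a compact subset of $GL^+(d)$, equation (3) gives $|A_{tt}|\le C(1+t)^{-1-\beta}$. For a pair in $\mathcal U$, both $A/(1+t)$ and $A_t$ therefore tend to the same limit $A_\infty$.

Given a small $\epsilon$, choose $T$ so that both are within $\epsilon$ of $A_\infty$ at time $T$, and $C\int_T^\infty(1+t)^{-1-\beta}dt<\epsilon$. By continuous dependence on $[0,T]$, the same holds for nearby pairs. A continuity argument keeps both quantities within $2\epsilon$ of $A_\infty$ for all $t\ge T$. They converge because $A_{tt}$ is integrable. ∎

**Similarity variables.** Translate time so that the data are given at $t=1$. Put
$$\sigma=\min(1,\beta/2),\qquad s=-t^{-\sigma}/\sigma\in[-1/\sigma,0),\qquad\zeta=\eta/t.$$
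Since $\mathcal N(t\zeta)=t^{-1-\beta}\mathcal N(\zeta)$, equation (2) becomes (11) with
$$a=(1-\sigma)t^\sigma\ge0,\qquad b=t^{2\sigma-\beta}\le1,\qquad\dot b\le0.\tag{18}$$
The global problem is now posed on a bounded interval.

We will also use the following observation:
$$M_{tt}=O(t^{-1-\beta})\quad\Longrightarrow\quad\frac d{ds}\frac Mt=t^{\sigma-1}(tM_t-M)=O(1).\tag{19}$$
Indeed, $(tM_t-M)_t=O(t^{-\beta})$, and the integral of this over $[1,t]$ is $O(t^{1-\sigma})$.

**Proof of Theorem B.** For each $x$ put
$$\bar F=A_x(t-1)/t,\qquad\bar G=\dot{\bar F}\bar F^{-1},\qquad\bar H=(\det\bar F)^{-\kappa}\bar F^{-T}\nabla^2w(x)\bar F^{-1}.$$
These solve (15) with zero error. They have the same initial values as the quantities $F,G,H$ formed from $\zeta$. By Lemma 8 and (19), $\bar F^{\pm1}$, $\bar G$ and $\bar H$ are bounded in terms of $\mathcal K$.

Let $\mathsf D=|F-\bar F|+|G-\bar G|+|H-\bar H|$. While $\sup_\Omega\mathsf D\le c(\mathcal K)$, the solution is $K$-bounded with $K=K(\mathcal K)$. Initially $E_N\le\varepsilon$, so by Proposition 5 the error in (15) is $O(\varepsilon)$. Since $a\ge0$, we obtain $\dot{\mathsf D}\le C\mathsf D+C\varepsilon$. The $s$-interval is bounded, so $\mathsf D\le C\varepsilon$.

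For small $\varepsilon_0$ this improves the assumption on $\mathsf D$. By Theorem A the solution exists for all $s<0$. By Proposition 5(2) it is freely expanding. The first estimate in (4) follows from $\mathsf D\le C\varepsilon$. The second follows from $\eta_{tt}=-t^{-1-\beta}\partial h$ and Lemma 1. ∎

**Proof of Corollary 2.** Every $G_0$ in the closure of $\nabla u_0(\Omega)$ satisfies $|(\mathrm{Id}+tG_0)z|\ge c(1+t)|z|$. So the pairs $(G_0,0)$ form a compact subset of $\mathcal U$. Let $\mathcal K$ be a compact neighbourhood of it in $\mathcal U$.

For the profile $\delta w$ we have $\varepsilon=O(\sqrt\delta)$ and $\ell_{\delta w}\le\sqrt\delta\,\ell_w$. Thus Theorem B applies for small $\delta$. Put $X=(\eta-x-tu_0)/(1+t)$. By (4) and Lemma 8, $|X|/\ell_w+|\nabla X|\to0$ as $\delta\to0$, uniformly in $t$ and $x$. Lemma 4, applied to the fixed profile $w$, shows that $X$ is $c/2$-Lipschitz for small $\delta$. ∎

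**Proof of Corollary 3.** Let $O$ be the rotation of $\mathbb R^2$ by $\pi/2$. Take $G_0=O\oplus0$ and $H_0=\operatorname{diag}(0,0,-1)$. The solution of (3) is $A=(\mathrm{Id}+tO)\oplus g$, where
$$g''=(1+t^2)^{-\kappa}g^{-1-\kappa},\qquad g(0)=1,\quad g'(0)=0.$$
The derivative $g'$ is strictly increasing, and multiplying by $g'$ gives $g'^2\le2\alpha$. Hence $(G_0,H_0)\in\mathcal U$.

The profile $w$ is nondegenerate, $\nabla u_0=G_0$, and $\nabla^2w-H_0=O(\delta)$ with all derivatives. Theorem B and Lemma 8 give a global solution such that $|\nabla\eta-A(t)|/(1+t)\to0$ uniformly as $\delta\to0$.

Since $|A(t)z|\ge c(1+t)|z|$, injectivity follows once any two points $x,x'$ of the domain $\Omega_\delta$ can be joined within it by a path of length at most $C|x-x'|$, uniformly in $\delta\leq1$. To construct the path, first move the point with larger $|x_3|$ vertically to the height of the other. Now $\Omega_\delta$ is the image of the fixed smooth connected domain $\Omega_1$ under $x_3\mapsto\sqrt\delta\,x_3$. This map shortens paths and preserves the distance between points of equal height. So a short path in $\Omega_1$ completes the construction.

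For negative times, apply the same argument to $-u_0$. ∎

## 7. Proof of Theorem C

### Part 1

By (8), $\eta_{tt}=t^{-1-\beta}\mathcal N(\eta/t)=O(t^{-1-\beta})$ in $\mathcal X$. Hence $\eta_t=v+O(t^{-\beta})$, and $F/t\to\nabla v$ in $\mathcal B$. The map $v$ is admissible because $\det(F/t)$ is bounded below.

### Part 2

Put $\tau=\log t$ and $\zeta=\eta/t$, and let primes denote $\tau$-derivatives. Equation (2) becomes
$$\mathcal R(\zeta):=\zeta''+\zeta'-e^{-\beta\tau}\mathcal N(\zeta)=0.$$
In the reversed time $s=-\tau\le0$, this is (11) with $a=-1$ and $b=e^{\beta s}$.

**Step 1: an approximate solution.** Suppose $R=O(e^{-\lambda\tau})$ in $\mathcal X$, with $0<\lambda\ne1$. Then $X''+X'=-R$ has a solution with $X,X',X''=O(e^{-\lambda\tau})$. It is given by
$$X'(\tau)=-e^{-\tau}\int_{\tau_*}^\tau e^{\tau'}R(\tau')\,d\tau',\qquad X(\infty)=0,$$
where $\tau_*$ is finite if $\lambda<1$ and infinite if $\lambda>1$. Suppose $\nabla\zeta\to\nabla v$ in $\mathcal B$ and $R=\mathcal R(\zeta)$. Then (8) gives $\mathcal R(\zeta+X)=O(e^{-(\lambda+\beta)\tau})$.

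Start from $\zeta=v$, whose residual is $O(e^{-\beta\tau})$. Repeat this correction, lowering $\lambda$ slightly if it equals $1$. After finitely many steps we reach a function $\zeta^\sharp$ whose residual has exponent $\lambda>1$. If $\beta>1$, then $\zeta^\sharp=v$.

Let $\nabla\xi\in\mathcal B$. The function $e^{-\tau}$ solves the homogeneous equation, so the residual of $\zeta^\sharp+e^{-\tau}\xi$ also has exponent greater than $1$. Continue correcting indefinitely. Sum the corrections as in Borel's lemma, switching them on with cutoffs at sufficiently rapidly increasing times. We obtain $\bar\zeta$, defined for large $\tau$, such that in every seminorm of $\mathcal X$,
$$\bar\zeta=\zeta^\sharp+e^{-\tau}\xi+o(e^{-\tau}),\qquad\mathcal R(\bar\zeta)=O(e^{-M\tau})\ \text{ for every }M.$$
Moreover $\nabla\bar\zeta\to\nabla v$ and $\nabla\bar\zeta'\to0$ in $\mathcal B$.

**Step 2: an exact solution.** Let $T$ be a large integer. For integers $j\ge T$, let $\zeta_j=\bar\zeta$ for $\tau\ge j$. For $\tau\le j$, let $\zeta_j$ be the exact solution with the Cauchy data of $\bar\zeta$ at $\tau=j$. Put $X_j=\zeta_{j+1}-\zeta_j$, which vanishes for $\tau\ge j+1$. We claim that all $\zeta_j$ exist on $[T,\infty)$ and that
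$$\|\nabla X_j\|_{(2)}+\|\nabla X_j'\|_{(0)}\le e^{-j}.\tag{20}$$

Assume the claim for indices below $j$. Consider an interval $(\tau_1,j+1]$, with $\tau_1\geq T$, on which (20) holds for $j$. There $\zeta_j$ and $\zeta_{j+1}$ are within $2e^{-T}$ of $\bar\zeta$ in these norms. By (8) they are $K$-bounded, with $K$ independent of $j$ and of large $T$. Proposition 5(2) gives
$$\|\nabla\zeta_j\|_{(n)}+\|\nabla\zeta_{j+1}\|_{(n)}\le C_ne^{C_nj}\quad\text{for every }n.$$

Apply Lemma 7 backward from $\tau=j+1$. The data agree, and the force is $\mathcal R(\bar\zeta)\mathbf 1_{\tau>j}$. So we may take $\delta=O(e^{-Mj})$ for any $M$. Choosing $\lambda=e^{-M'j}$, with $M'$ large and then $M$ larger, shows that each $\|\nabla X_j\|_{(n)}$ decays faster than any exponential in $j$.

Insert this in the equation for $X_j$, use (8), and integrate from $j+1$. We get
$$\|X_j\|_{\mathcal X,n}+\|X_j'\|_{\mathcal X,n}\le C_{n,M}e^{-Mj}\quad\text{for all }n,M,$$
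with constants independent of $T$. For large $T$ this improves (20). The claim follows by continuity and the continuation criterion.

Thus $\zeta=\bar\zeta+\sum_{j\ge T}X_j$ is an exact regular solution on $[T,\infty)$. The difference $\zeta-\bar\zeta$ and its $\tau$-derivative are $O(e^{-M\tau})$ in $\mathcal X$ for every $M$. So $\eta^\xi=t\zeta$ is freely expanding with asymptotic velocity $v$, and
$$\eta^\xi=t\zeta^\sharp+\xi+o(1)\quad\text{in }\mathcal X.$$

Let $\eta_*$ be the solution with $\xi=0$. Then $\eta^\xi-\eta_*\to\xi$, and for $\beta>1$ we have $\eta^\xi=tv+\xi+o(1)$. In all cases $\eta^\xi/t-v-\xi/t\to0$ in $\mathcal X$. Lemma 4 gives the bi-Lipschitz assertion for $\eta^\xi$.

**Step 3: there are no other solutions.** Let $X$ be the difference of two freely expanding solutions with asymptotic velocity $v$. Then $X_t\to0$ in $\mathcal X$. Use (8) and integrate $X_{tt}$ from infinity. For $\lambda\le1$ this gives
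$$\nabla X=O(t^\lambda)\text{ in }\mathcal B\quad\Longrightarrow\quad X_t=O(t^{\lambda-1-\beta})\text{ in }\mathcal X.\tag{21}$$

Let $\eta$ be any such solution. Apply (21) repeatedly to $X=\eta-\eta_*$, starting from $\lambda=1$. After finitely many steps $X_t$ is integrable in $\mathcal X$. Hence $\xi=\lim X$ exists and $\nabla\xi\in\mathcal B$.

Now take $X=\eta-\eta^\xi$, which tends to $0$ in $\mathcal X$. We may integrate $X_t$ from infinity as well. Iterating (21) gives $X,X_t=O(t^{-M})$ in $\mathcal X$ for every $M$.

For large $\tau$, both $\eta/t$ and $\eta^\xi/t$ are $K$-bounded. Apply Lemma 7 backward from a time $\tau_1$, with $\delta=O(e^{-M\tau_1})$. Let $\tau_1\to\infty$ and then $\lambda\to0$. This gives $\nabla X=0$ for large $t$. Then $X_{tt}=0$, and so $X=0$. Thus $\eta=\eta^\xi$, which proves the bijection.

### Part 3

The function $\tilde w=e^\phi w$ is a profile. Its length scale $\ell$ and its seminorms are comparable to those of $w$. The operator $\mathcal N$ is linear in $w$. So on a fixed interval $[0,T]$, the map $\eta$ solves the equation for $\tilde w$ with a force that tends to $0$ in $\mathcal X$ as $\phi\to0$ in $\mathcal B$.

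We first prove continuous dependence on $[0,T]$. Let $\tilde\eta$ be the perturbed solution, put $Y=\nabla(\tilde\eta-\eta)$, and fix $n$. While $\|Y\|_{(2)}+\|Y_t\|_{(0)}$ is small, $\tilde\eta$ is $K$-bounded for a fixed $K$. Proposition 5(2) then bounds $\|Y\|_{(n+3)}$.

By Lemma 7, $\|Y\|_{(n+2)}$ is as small as we wish if the perturbation is small enough. By (8) and the equation, so is $\|Y_t\|_{(n)}$. A continuity argument shows that $\tilde\eta$ exists on $[0,T]$ and is close to $\eta$ in these norms.

Now pass to the variables (18). Since $\eta$ is freely expanding, (19) shows that $(\nabla\zeta)^{\pm1}$ and $\nabla\dot\zeta$ are bounded in $\mathcal B$ on $[-1/\sigma,0)$. So there is a $K$ for which $\zeta$ satisfies the hypotheses of Lemma 6, with a factor two to spare, at every time.

Choose $s_1\in(-s_K,0)$ in this interval. By continuous dependence, a sufficiently small perturbation exists up to $s_1$ and satisfies the hypotheses of Lemma 6 there. By that lemma and Theorem A, it exists and is $K$-bounded on all of $[s_1,0)$. By Proposition 5(2) it is freely expanding. ∎
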